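\documentclass[twoside,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\def\k{\Bbbk}
\def\QQ{\mathbb{Q}}
\def\LL{\mathbb{L}}
\def\II{\mathbb{I}}
\def\g{\mathfrak{g}}
\def\a{\mathfrak{a}}
\def\m{\mathfrak{m}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\Ext{\mathrm{Ext}}
\def\Tor{\mathrm{Tor}}
\def\rad{\mathrm{rad}}
\def\id{\mathrm{id}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{\sc Remark}

\title{Central elements of unbounded degree in homotopy Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd integer $q\geqslant 3$, we construct a simply connected finite complex of dimension $16$ whose rational homotopy Lie algebra has a non-zero central element of degree $q$. Hence the dimension of a finite complex does not bound the degrees of the centre or of the radical of this Lie algebra. The complexes are formal and have only even-dimensional cells. Their cohomology rings are Artinian local rings with $\m^7=0$, whose homotopy Lie algebras have central elements in any prescribed odd degree $q\geqslant 3$.
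\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\paragraph*{\bf The radical of the homotopy Lie algebra}
Let $X$ be a simply connected finite complex of dimension $N$ and let $L_X=\pi_*(\Omega X)\otimes\QQ$ be its rational homotopy Lie algebra. When $L_X$ is finite dimensional, it is concentrated in degrees at most $2N-2$, by a theorem of Friedlander and Halperin \cite{FrH79}. In general $L_X$ is infinite dimensional, but it contains three finite dimensional subspaces
\[
G_X\ \subset\ Z(L_X)\ \subset\ \rad\, L_X\ .
\]
The first one is formed by the Gottlieb elements, the second one is the centre, and the third one is the \emph{radical}, that is the sum of the solvable ideals. Their finiteness is due to F\'elix and Halperin \cite{FH82} for $G_X$, and to F\'elix, Halperin, Jacobsson, L\"ofwall and Thomas \cite{FHJLT88} for the radical.

\medskip

These theorems do not say in which degrees the three subspaces live. The \emph{$2N$-conjecture} of F\'elix and Halperin predicts that the bound $2N-2$ holds for $G_X$. Its strong form asks for the same bound for the centre and for the radical. We show that this strong form is false, and that no other function of $N$ can be used instead.

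\medskip

\textbf{Theorem \ref{thm:Spaces}.}
\emph{For every odd integer $q\geqslant 3$, there exists a simply connected formal finite complex $X$ of dimension $16$, with cells in even dimensions only, such that
\[
Z(L_X)=\rad\, L_X=\QQ\, x\ , \qquad \text{with}\quad x\neq 0 \quad\text{and}\quad |x|=q\ .
\]}

\paragraph*{\bf Local rings}
A commutative Noetherian local ring $(R,\m,\k)$ also has a homotopy Lie algebra $\pi^*(R)$, whose enveloping algebra is $\Ext_R(\k,\k)$, see \cite[Chapter~10]{Avr98}. Its radical is again finite dimensional \cite{FHJLT88}. Here the expected bound is $2$: this question goes back to Jacobsson \cite{Jac84} for the centre and to Avramov and Halperin \cite{AH87} for the radical. Our examples show that every odd degree $q\geqslant 3$ occurs, for rings of bounded Loewy length.

\medskip

\textbf{Theorem \ref{thm:Rings}.}
\emph{For every field $\k$ of characteristic $0$ and every odd integer $q\geqslant 3$, there exists a commutative Artinian local $\k$-algebra $(R,\m,\k)$ with $\m^7=0$ such that the centre and the radical of $\pi^*(R)$ are equal, one-dimensional, and contained in $\pi^q(R)$.}

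\medskip

\paragraph*{\bf Absorbing the syzygies}
We begin with a graded Lie algebra $L$ which has a central element $x$ of degree $q$, although its homology looks like that of a Koszul Lie algebra up to order $6$. A small skeleton of its classifying space then has a homotopy Lie algebra which is an extension of $L$ by a free Lie algebra on a module of syzygies. Extensions of this shape are classical, see Lemaire \cite{Lem74}, L\"ofwall \cite{Lof86} and Anick \cite{Ani82}. The element $x$ acts non-trivially on the syzygies, so it is no longer central.

\medskip

To repair this, we adjoin a module $M$ annihilated by $x$, using cells of small dimension, and we identify the generating syzygies with elements of the new module. Two difficulties appear. First, the cells which present $M$ have syzygies of their own. We induce $M$ along a free associative algebra, which makes it large enough to receive these too. This step is in the spirit of the embedding theorem of Higman, Neumann and Neumann \cite{HNN49}. Second, the identifications create new cycles. The leading term of such a cycle is a multiple of $x$, and since $x$ is odd we have $x^2=0$. So no further correction is needed and the complex is finite.

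\medskip

\paragraph*{\bf What remains open}
The element $x$ lies in an even homotopy group of $X$, so it is not a Gottlieb element \cite{FH82}. We do not settle the $2N$-conjecture for Gottlieb groups, nor the corresponding question for central elements of even degree. Theorem~\ref{thm:Spaces} shows that a bound in those cases cannot follow from centrality alone, regardless of parity.

\medskip

\paragraph*{\bf Conventions}
The ground field $\k$ has characteristic $0$. Graded Lie algebras are concentrated in positive degrees and finite dimensional in each degree, and they obey the Koszul sign rule. We write $V^\vee$ for the graded dual and $s$ for the suspension. The Chevalley--Eilenberg complex of a graded Lie algebra $L$ with coefficients in a module $P$ is denoted by $C_j(L;P)=\Sym^j(sL)\otimes P$. The \emph{length} of a chain $sy_1\cdots sy_j\otimes p$ is $j$ and its \emph{weight} is $|y_1|+\cdots+|y_j|+|p|$. The differential preserves the weight. We refer to \cite[Chapter~2]{LV12} for twisting morphisms and twisted tensor products, and to \cite[Sections~21--24]{FHT01} for Lie models. We will use that a graded subalgebra of a free graded Lie algebra is free \cite[Section~21]{FHT01}.

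\section{Almost Koszul Lie algebras with a centre}\label{sec:Lie}

The dimension of our complexes will be controlled by the weights of the first homology groups of a Lie algebra $L$. In this section, we show that these weights can be as small as possible while the centre of $L$ lies in an arbitrary degree. Algebras which are Koszul up to a high order without being Koszul were first found by Roos \cite{Roo93}.

\begin{definition}[Koszul up to order $m$]
A graded Lie algebra $L$ is \emph{Koszul up to order $m$} if $H_j(L)$ is concentrated in weight $j$, for every $j\leqslant m$.
\end{definition}

Let $q\geqslant 3$ and let $V_0,\ldots,V_q$ be vector spaces of dimension $7$. We consider the graded associative algebra of strictly upper triangular block matrices
\[
\a=\bigoplus_{0\leqslant a<b\leqslant q}\a_{ab}\ ,\qquad \a_{ab}=\Hom(V_b,V_a)\quad\text{placed in degree } b-a\ .
\]
Let $L(q)$ be the space $\a$ equipped with the graded commutator. Its component $\a_{0q}$ of degree $q$ is non-zero and central.

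\medskip

We need the following classical decomposition of mixed tensors, see \cite{Koi89, BCHLLS94}. A tensor in $V^{\otimes i}\otimes (V^\vee)^{\otimes j}$ is \emph{traceless} if all its contractions vanish. When $\dim V\geqslant i+j$, the space $V^{\otimes i}\otimes (V^\vee)^{\otimes j}$ is a direct sum indexed by the partial matchings between the factors $V$ and the factors $V^\vee$. The summand attached to a matching is obtained by placing the identity tensor on each matched pair and an arbitrary traceless tensor on the remaining factors.

\begin{proposition}\label{prop:AlmostKoszul}
The graded Lie algebra $L(q)$ is Koszul up to order $6$.
\end{proposition}

\begin{proof}
We work with the Chevalley--Eilenberg cochain algebra $C^\bullet$ of $L(q)$. The canonical Maurer--Cartan element $\xi\in C^1\otimes\a$ has components $\xi_{ab}\in C^1\otimes \a_{ab}$, of odd total degree, which satisfy
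\[
d\xi_{ab}=-\sum_{a<c<b}\xi_{ac}\,\xi_{cb}\ .
\]
Call \emph{path of length $\ell$} from $a$ to $b$ a sequence $\sigma=(a=a_0<a_1<\cdots<a_\ell=b)$, and put $\xi_\sigma=\xi_{a_0a_1}\cdots\xi_{a_{\ell-1}a_\ell}$. By the Leibniz rule, $d\xi_\sigma$ is the signed sum of the $\xi_{\sigma'}$, where $\sigma'$ is obtained from $\sigma$ by inserting one index. Let $\Delta_{ab}$ be the complex spanned by the paths from $a$ to $b$ with this differential. Up to a shift, it is the augmented cochain complex of the simplex with vertices $a+1,\ldots,b-1$. So it is acyclic unless $b=a+1$.

\medskip

Consider the complex $\Sigma=\bigoplus_{a<b}\Delta_{ab}\otimes\a_{ab}^\vee$, where $\sigma\otimes\lambda$ is given the length of $\sigma$ and the weight $b-a$. Taking matrix coefficients of the products $\xi_\sigma$ defines a chain map $\Sigma\to C^\bullet$, and then a morphism of commutative dg algebras
\[
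\Phi\ \colon\ \Sym(\Sigma)\longrightarrow C^\bullet
\]
which preserves length and weight. Let $\Sym(\Sigma)^0$ be the part of $\Sym(\Sigma)$ which is traceless with respect to each of the spaces $V_c$. The differential of $\Sym(\Sigma)$ only affects the factors $\Delta_{ab}$, so $\Sym(\Sigma)^0$ is a direct summand of this complex. Its cohomology is thus a summand of $\Sym(H(\Sigma))$, where the weight is equal to the length.

\medskip

It remains to see that $\Phi\colon\Sym(\Sigma)^0\to C^\bullet$ is bijective in each length $j\leqslant 7$. In a summand $\a_{a_1b_1}^\vee\otimes\cdots\otimes\a_{a_jb_j}^\vee$ of $(\a^\vee)^{\otimes j}$, the spaces $V_c$ and $V_c^\vee$ occur at most $j$ times in total. So the decomposition of mixed tensors applies for every $c$. A family of partial matchings, one for each $c$, links the $j$ factors into disjoint paths; no cycle can appear since the indices increase along the links. Placing identity tensors along a path is dual to the matrix product. Passing to coinvariants under the symmetric group forgets the numbering of the $j$ factors. Hence $C^j$ is the direct sum, over the unordered families of paths of total length $j$, of the suitably symmetrised traceless tensors in the end factors of these paths. This is the length $j$ part of $\Sym(\Sigma)^0$, and the identification is given by $\Phi$.
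\end{proof}

\begin{remark}
This is the method used by Hanlon \cite{Han88} to compute the stable homology of matrix Lie algebras. For the ordinary commutator on $\a$, the statement is a consequence of Kostant's theorem \cite{Kos61}.
\end{remark}

\section{Two linear complexes}\label{sec:Linear}

The quotient of the enveloping algebra by a central element has relations of high degree. We remove them by a truncation, as in the study of regularity over Koszul algebras \cite{AE92}.

\medskip

{\sc Assumption.} Until Theorem~\ref{thm:Main} included, $L$ is a graded Lie algebra which is Koszul up to order $6$, the element $x\in L$ is non-zero, central and of odd degree $q$, and $y$ is a non-zero element of $L_2$.

\medskip

The Lie algebra $L$ is generated by $L_1$. Let $A=UL$ be its enveloping algebra, so that $A/xA=U(L/\k x)$. We put
\[
r=4q\ ,\qquad M=(A/xA)_{\geqslant r}\ ,\qquad g=y^{2q}\in M_r\ .
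\]

\begin{lemma}\label{lem:M}\leavevmode
\begin{enumerate}
\item One has $x^2=0$ in $A$ and $xM=0$. The annihilator of $g$ in $A$ is equal to $xA$.
\item For $j\leqslant 3$, the space $H_j(L;M)$ is concentrated in weight $r+j$.
\end{enumerate}
\end{lemma}

\begin{proof}\leavevmode
\begin{enumerate}
\item We have $2x^2=[x,x]=0$. Since $y$ is even, the Poincar\'e--Birkhoff--Witt theorem shows that right multiplication by $y$ is injective on $U(L/\k x)$.

\item The chains of length $j$ have weight at least $r+j$. For the upper bound, we use the exact sequence
\[
H_{j+1}\big(L;(A/xA)/M\big)\longrightarrow H_j(L;M)\longrightarrow H_j(L;A/xA)\ .
\]
The module on the left has a finite filtration by trivial modules of degrees at most $r-1$. As $j+1\leqslant 6$, the left-hand term has weights at most $r+j$. The algebra $A$ is free over the exterior algebra on $x$, so multiplication by $x$ gives a free resolution $\cdots\to A\to A\to A$ of $A/xA$. The right-hand term therefore has weight $jq\leqslant r$. \qedhere
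\end{enumerate}
\end{proof}

Let $B_j$ be the space of cycles of weight $j$ in $C_j(L)$ and let $D_j$ be the space of cycles of weight $r+j$ in $C_j(L;M)$. These spaces are finite dimensional and contain no non-zero boundary. So $B_j\cong H_j(L)$ for $j\leqslant 6$ and $D_j\cong H_j(L;M)$ for $j\leqslant 3$. Notice that $B_1=sL_1$ and $D_0=M_r$. We denote the dual spaces by
\[
S_j=B_j^\vee\qquad\text{and}\qquad E_j=D_j^\vee\ .
\]
The cochains of $L$ whose weight exceeds their length span, together with their coboundaries, a dg ideal with quotient $S=\bigoplus_j S_j$. So $S$ is a commutative algebra generated by $S_1$. In the same way, $E=\bigoplus_j E_j$ is an $S$-module. Dually, $B=\bigoplus_j B_j$ is a subcoalgebra of $C(L)$ and $D=\bigoplus_j D_j$ is a subcomodule of $C(L;M)$. Therefore $A\otimes B$ and $A\otimes D$ are subcomplexes of the standard free resolutions $A\otimes C(L)$ of $\k$ and $A\otimes C(L;M)$ of $M$.

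\begin{proposition}\label{prop:Exact}
The following two sequences of $A$-modules are exact:
\begin{gather*}
A\otimes B_6\to A\otimes B_5\to\cdots\to A\otimes B_0\to\k\to 0\ ,\\
A\otimes D_3\to A\otimes D_2\to A\otimes D_1\to A\otimes D_0\to M\to 0\ .
\end{gather*}
\end{proposition}

\begin{proof}
Let $F$ be the quotient of the standard resolution by the subcomplex in question, and let $m=6$ or $m=3$ accordingly. This is a non-negative complex of free graded $A$-modules which are bounded below. By the above, $H_j(\k\otimes_A F)=0$ for $j\leqslant m$. If $H_j(F)$ is the first non-zero homology module of $F$, then $H_j(\k\otimes_AF)\cong\k\otimes_AH_j(F)$ is non-zero by the graded Nakayama lemma. So $H_j(F)=0$ for $j\leqslant m$, and the subcomplex has the homology of the resolution in lengths at most $m-1$.
\end{proof}

\section{The absorbing ring}\label{sec:Ring}

The two complexes of Proposition~\ref{prop:Exact} end with the spaces $B_6$ and $D_3$. We now build a ring in which each of their elements is tied to the element $g$, by means of a new generator.

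\medskip

We write $S_{\leqslant m}=S/S_{>m}$ and $E_{\leqslant m}=E/E_{>m}$. Let $J=S_6\oplus E_3$, and let $W=W'\oplus W''$ be a second copy of this direct sum, with the identification $\iota\colon W\to J$.

\begin{definition}[Absorbing ring]\label{def:Ring}
The \emph{absorbing ring} is the vector space
\[
R=S_{\leqslant 6}\ \oplus\ E_{\leqslant 3}\ \oplus\ \big(S_{\leqslant 5}\otimes W\big)\ .
\]
Its product is that of the trivial square-zero extension of the algebra $S_{\leqslant 6}$ by the last two summands, with one exception: for $w\in S_0\otimes W=W$ and $e\in E_0=M_r^\vee$, we set
\[
w\cdot e=e\cdot w=e(g)\,\iota(w)\ \in J\ .
\]
\end{definition}

\begin{lemma}\label{lem:Ring}
The absorbing ring is a finite dimensional commutative associative local algebra, whose maximal ideal satisfies $\m^7=0$. Its product is homogeneous for each of the following two gradings, which are additive on $S_{\leqslant 5}\otimes W$:
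\[
\begin{array}{c|cccc}
 & S_j & E_j & W' & W''\\ \hline
\text{degree} & 2j & 6+2j & 6 & 6\\
\text{level} & j & 5+j & 1 & 3
\end{array}
\]
The top degree of $R$ is equal to $16$.
\end{lemma}

\begin{proof}
Write the product on $\m$ as $ab+\beta(a,b)$, where $ab$ is the product of the trivial extension. The symmetric map $\beta$ vanishes when one of its arguments is a product $ab$ or lies in $J$. It takes values in $J$, which annihilates $\m$ in the trivial extension. So both bracketings of a triple product in $\m$ are equal to $abc$. This proves associativity and $\m^7=0$.

The map $\beta$ is homogeneous: $J$ has degree $12=6+6$, and $S_6$ and $E_3$ have levels $6=1+5$ and $8=3+5$. Finally we have $B_6\neq 0$. Otherwise Proposition~\ref{prop:Exact} would give a finite free resolution of $\k$ over $A$, and so over the exterior algebra on $x$, which is impossible. Hence the component $S_5\otimes W$ of degree $16$ is non-zero.
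\end{proof}

Let $\LL$ be the Quillen construction on $R$: it is the free graded Lie algebra on $s^{-1}\m^\vee$, with the quadratic differential dual to the product. Dual elements keep the same degree and level, and the desuspension lowers both by $1$. So the differential of $\LL$ lowers the degree and the level by $1$. Only the degree is used for signs. The homology $H(\LL)$ has two classical interpretations.

\begin{itemize}
\item For $\k=\QQ$, the dg Lie algebra $\LL$ is a model of the simply connected formal space with cohomology ring $R$. This rational homotopy type is represented by a finite complex $X$ with one cell for each element of a homogeneous basis of $R$, and $L_X\cong H(\LL)$, see \cite{Qui69} and \cite[Sections~9 and~24]{FHT01}.

\item The enveloping algebra of $\LL$ is the cobar construction of $R^\vee$, whose homology is $\Ext_R(\k,\k)$. All the generators of $\LL$ are odd. So $H(\LL)$, graded by the length of brackets, is the homotopy Lie algebra $\pi^*(R)$.
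\end{itemize}

\section{Twisted homology}\label{sec:Twisted}

The Lie algebra $\LL$ maps onto the product of $L$ with a free Lie algebra. In this section, we compute the homology of the corresponding twisted tensor product. In topological terms, this is the homology of a homotopy fibre, together with its holonomy action.

\medskip

Let $(f_i)$ be a basis of $J^\vee=B_6\oplus D_3$ adapted to this decomposition, and let $u_i=s^{-1}(f_i\circ\iota)$ be the corresponding generators in $s^{-1}W^\vee$. They have level $0$ or $2$. We denote by $\g$ the product of $L$, placed in level $0$, with the free graded Lie algebra on the $u_i$. Its enveloping algebra is
\[
U=T\otimes A\ ,\qquad\text{where}\quad T=\k\langle u_i\rangle\ .
\]
The augmentation ideal of $T$ is the free left module $T^+=\bigoplus_i Tu_i$.

\medskip

Let $\pi\colon\LL\to\g$ be the morphism of Lie algebras which is the identity on $s^{-1}B_1=L_1$ and on the $u_i$, and which sends the other generators to $0$. It is surjective and it preserves the degree and the level. It also vanishes on boundaries. Indeed, brackets of two elements of $L_1\oplus s^{-1}W^\vee$ occur only in the differential of $s^{-1}B_2$, where they are relations of $L$, and in the differential of $s^{-1}(B_1\otimes W^\vee)$, where they are commutators between the two factors of $\g$. So $\pi$ corresponds to a twisting morphism $\tau\colon R^\vee\to U$. We consider the dg left $U$-module
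\[
C=U\otimes_\tau R^\vee\ ,
\]
and we write $\widetilde{H}(C)$ for the kernel of the augmentation $H(C)\to\k$.

\begin{proposition}\label{prop:Twisted}\leavevmode
\begin{enumerate}
\item The element $x$ acts by zero on $H(C)$.
\item The $U$-module $\widetilde{H}(C)$ is concentrated in levels at least $5$, and it is generated in levels at most $8$.
\item The space $\widetilde{H}(C)$ is infinite dimensional, and its annihilator in $\g$ is equal to $\k x$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first simplify the complex. Put $K=A\otimes B_{\leqslant 5}$ and $G=A\otimes D_{\leqslant 2}$, with $K_j=A\otimes B_j$ and $G_j=A\otimes D_j$. Let $e_i$ be the image of $1\otimes f_i$ under the first map of the relevant sequence of Proposition~\ref{prop:Exact}; it lies in $K_5$ or in $G_2$. That proposition shows that
\[
H(K)=\k\oplus Z'\qquad\text{and}\qquad H(G)=M\oplus Z''\ ,
\]
where $Z'\subset K_5$ and $Z''\subset G_2$ are the $A$-modules generated by the cycles $e_i$. In particular, $H_1(G)=0$.

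The subcomplex $U\otimes B_{\leqslant 5}\otimes(\k\oplus W^\vee)$ of $C$ is the tensor product of $K$ with the free resolution $T\otimes(\k\oplus W^\vee)$ of $\k$ over $T$. It projects quasi-isomorphically onto $K$, on which $T^+$ acts by zero. So we can replace $C$ by its quotient
\[
C'=K\ \oplus\ (T\otimes G)\ \oplus\ (U\otimes J^\vee)\ .
\]
The first two summands are subcomplexes. By Definition~\ref{def:Ring}, the differential of the third one is given by
\begin{equation}\label{eq:Absorb}
d(1\otimes f_i)=e_i\pm u_i\otimes g\ .
\end{equation}
For $w\in U\otimes J^\vee$, we write accordingly $dw=\varphi(w)+\psi(w)$, with $\varphi(w)\in K_5\oplus(T\otimes G_2)$ and $\psi(w)\in T\otimes G_0$. We make two observations.

\begin{itemize}
\item[(a)] The image of $H(K)\oplus H(T\otimes G)$ in $H(C')$ is generated over $U$ by $\k$ and $M$. Indeed, Equation~\eqref{eq:Absorb} makes each $e_i$ homologous to a multiple of $g$. As $x$ is central in $U$ and annihilates $\k$ and $M$, it annihilates this image.

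\item[(b)] The element $\psi(w)$ is a boundary in $T\otimes G$ if and only if $w\in xU\otimes J^\vee$. Indeed, for $w=\sum_i w_i\otimes f_i$, its class in $T\otimes M$ is $\sum_i\pm w_i\,(u_i\otimes g)$. The terms of this sum lie in the independent summands $Tu_i\otimes M$. By Lemma~\ref{lem:M}, it vanishes if and only if each $w_i$ lies in $T\otimes xA=xU$.
\end{itemize}

We can now prove the three statements.

\begin{enumerate}
\item Write a cycle of $C'$ as $c=\eta+\zeta+w$, with $w\in U\otimes J^\vee$, with $\zeta\in T\otimes G_1$, and with $\eta$ in the sum of the other components. The components of the equation $dc=0$ read
\[
d\eta=0\ ,\qquad \varphi(w)=0\ ,\qquad d\zeta+\psi(w)=0\ .
\]
By~(b), the element $w$ is a multiple of $x$. Since $x^2=0$, we get $xw=0$, and so $xc=x\eta+x\zeta$. The cycle $x\eta$ is a boundary by~(a). Moreover $d(x\zeta)=\pm\psi(xw)=0$, so $x\zeta$ is a cycle in $T\otimes G_1$. It is a boundary since $H_1(G)=0$.

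\item The same equations show that the quotient of $H(C')$ by the image considered in~(a) is the module
\[
Y=\{w\in xU\otimes J^\vee\mid\varphi(w)=0\}\ .
\]
Since $T^+$ acts by zero on $K$ and $T$ acts freely on $T\otimes G$, we have
\[
Y=Y'\ \oplus\ \big(T^+\otimes xA\otimes B_6\big)\ \oplus\ \big(T\otimes Y''\big)\ ,
\]
where $Y'$ and $Y''$ are the kernels of $\varphi$ on $xA\otimes B_6$ and on $xA\otimes D_3$. The space $B_6$ has level $6$, the space $D_3$ has level $8$, and the $u_i$ have level $0$ or $2$. So $Y$ is generated in levels $6$ and $8$. By~(a), the kernel of the surjection $\widetilde{H}(C)\to Y$ is generated by the image of $M$, which has level $5$.

\item Since $B_6\neq 0$, the submodule $T^+\otimes xA\otimes B_6$ of $Y$ is a non-zero free module over $U/xU$. So $\widetilde{H}(C)$ is infinite dimensional and its annihilator in $\g$ is contained in $\g\cap xU=\k x$. The reverse inclusion is Point~(1). \qedhere
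\end{enumerate}
\end{proof}

\section{The homotopy Lie algebra}\label{sec:Homotopy}

Proposition~\ref{prop:Twisted} describes the action of $x$ on the kernel of $\pi$ only modulo brackets. The levels were chosen so that no bracket can occur where it matters.

\medskip

Let $\II$ be the kernel of $\pi\colon\LL\to\g$. It is free as a graded Lie algebra. Its abelianisation $Q=\II/[\II,\II]$ is a dg $U$-module. Since the generators of $\g$ are images of cycles, we have a short exact sequence of graded Lie algebras
\begin{equation}\label{eq:Extension}
0\to H(\II)\to H(\LL)\to\g\to 0\ .
\end{equation}

\begin{lemma}\label{lem:Q}
The $U$-module $H(Q)$ is isomorphic to $s^{-1}\widetilde{H}(C)$. In particular, it is concentrated in levels at least $4$ and generated in levels at most $7$.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $U\LL$, which is the free left $U\LL$-module on $s^{-1}\m^\vee$. Forgetting the differentials, we have $\Tor^{U\LL}_*(U,\k)=H_*(\II;\k)$, which is equal to $Q$ in homological degree $1$. So applying $U\otimes_{U\LL}-$ to the sequence $0\to I\to U\LL\to\k\to 0$ gives the exact sequence
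\[
0\to Q\to U\otimes_{U\LL}I\to U\to\k\to 0\ ,
\]
where the first map is $z\mapsto 1\otimes z$. These are morphisms of dg $U$-modules, and $C$ is the cone of the middle one. The result follows from this and from Proposition~\ref{prop:Twisted}.
\end{proof}

\begin{proposition}\label{prop:Free}
The Lie algebra $H(\II)$ is free and vanishes in levels at most $3$. The natural map $h\colon H(\II)\to H(Q)$ identifies $H(Q)$ with the abelianisation of $H(\II)$, and it is bijective in levels at most $7$.
\end{proposition}

\begin{proof}
The lower central series of $\II$ is finite in each degree, and its associated graded is the free Lie algebra on the complex $Q$. We get a convergent spectral sequence of Lie algebras whose first page is the free Lie algebra on $H(Q)$. Its differentials lower the level by $1$ and increase the length of brackets, and $h$ is its edge map. By Lemma~\ref{lem:Q}, the first page vanishes in levels at most $3$, and its brackets of length at least $2$ have level at least $8$. So $H(\II)$ vanishes in levels at most $3$, and $h$ is bijective in levels at most $7$.

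We have $h([a,z])=\pi(a)\,h(z)$, for $a\in H(\LL)$ and $z\in H(\II)$. By \eqref{eq:Extension}, the image of $h$ is thus a $U$-submodule of $H(Q)$. It contains the generators, so $h$ is surjective. Hence all the generators of the first page are permanent cycles and the spectral sequence degenerates. It follows that any lift of a basis of $H(Q)$ generates $H(\II)$ freely.
\end{proof}

In level $0$, the map $H(\LL)\to\g$ is bijective. We denote by $\tilde{x}\in H(\LL)$ the unique element of level $0$ above $x$. It is a non-zero linear combination of brackets of $q$ generators of degree $1$.

\begin{theorem}\label{thm:Main}
The centre and the radical of $H(\LL)$ are both equal to $\k\tilde{x}$.
\end{theorem}

\begin{proof}
Let $\mathfrak{h}$ be the subalgebra of $H(\LL)$ generated by the elements of level at most $2$ and by the elements of $H(\II)$ of level at most $7$. It maps onto $\g$. So the image of $\mathfrak{h}\cap H(\II)$ under $h$ is a $U$-submodule of $H(Q)$, and it contains the generators. By Proposition~\ref{prop:Free}, the subalgebra $\mathfrak{h}\cap H(\II)$ surjects onto the abelianisation of the positively graded Lie algebra $H(\II)$, so it is equal to $H(\II)$. This proves $\mathfrak{h}=H(\LL)$.

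\medskip

Let $a\in H(\LL)$ have level at most $2$. Since $x$ is central in $\g$, the bracket $[\tilde{x},a]$ lies in $H(\II)$. It has level at most $2$, so it vanishes. Now let $z\in H(\II)$ have level at most $7$. The bracket $[\tilde{x},z]$ has the same level as $z$, and
\[
h([\tilde{x},z])=x\,h(z)=0
\]
by Proposition~\ref{prop:Twisted}. As $h$ is injective in these levels, we get $[\tilde{x},z]=0$. Hence $\tilde{x}$ commutes with a generating set, so it is central.

\medskip

Conversely, let $\mathfrak{r}$ be a solvable graded ideal of $H(\LL)$. The Lie algebra $H(\II)$ is free on infinitely many generators. Each of its non-zero graded ideals is therefore an infinite dimensional free Lie algebra, which is not solvable. So $\mathfrak{r}\cap H(\II)=0$. It follows that $\mathfrak{r}$ embeds into $\g$ and commutes with $H(\II)$. Its image annihilates $H(Q)$, so it is contained in $\k x$ by Proposition~\ref{prop:Twisted}. Applying this to the solvable ideal $\mathfrak{r}+\k\tilde{x}$, we get $\mathfrak{r}\subset\k\tilde{x}$. This argument applies both to the grading by degree and to the grading by length of brackets, since $\II$ is homogeneous for each of them.
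\end{proof}

It remains to apply this result to the Lie algebras of Section~\ref{sec:Lie}.

\begin{theorem}\label{thm:Spaces}
For every odd integer $q\geqslant 3$, there exists a simply connected formal finite complex $X$ of dimension $16$, with cells in even dimensions only, such that the centre and the radical of $L_X$ are equal, one-dimensional, and concentrated in degree $q$.
\end{theorem}

\begin{proof}
Take $\k=\QQ$ and $L=L(q)$, with non-zero elements $x\in\a_{0q}$ and $y\in\a_{02}$. The assumption of Section~\ref{sec:Linear} holds by Proposition~\ref{prop:AlmostKoszul}. By Lemma~\ref{lem:Ring}, the absorbing ring is concentrated in even degrees and has top degree $16$. Let $X$ be the formal finite complex associated to it. Then $L_X\cong H(\LL)$ and Theorem~\ref{thm:Main} applies.
\end{proof}

The bound $2N-2$ is equal to $30$ for these complexes, so it fails for every odd $q\geqslant 31$. In terms of homotopy groups, the element $\tilde{x}$ is a non-zero class of $\pi_{q+1}(X)\otimes\QQ$ whose Whitehead product with every rational homotopy class vanishes.

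\begin{theorem}\label{thm:Rings}
For every field $\k$ of characteristic $0$ and every odd integer $q\geqslant 3$, there exists a commutative Artinian local $\k$-algebra $(R,\m,\k)$ with $\m^7=0$ such that the centre and the radical of $\pi^*(R)$ are equal, one-dimensional, and contained in $\pi^q(R)$.
\end{theorem}

\begin{proof}
Let $R$ be the absorbing ring associated to the same data over $\k$. Then $\pi^*(R)$ is $H(\LL)$ graded by the length of brackets, and $\tilde{x}$ has length $q$. We conclude by Lemma~\ref{lem:Ring} and Theorem~\ref{thm:Main}.
\end{proof}

\end{document}
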